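\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{re}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\cu}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ez}{\mathbf e_z}
\newcommand{\bX}{\mathbf X}
\newcommand{\ba}{\mathbf a}
\newcommand{\sC}{\mathsf C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Sheared MHS equilibria in prescribed domains]{Magnetohydrostatic equilibria with arbitrary shear in open sets of toroidal domains}
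\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that magnetohydrostatic equilibria with nested pressure tori, arbitrary magnetic shear and any finite regularity exist in open sets of toroidal domains of every knot type. The pressure and rotational transform profiles can be prescribed, provided that the first has no critical points and the second is Diophantine at the boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A static, perfectly conducting plasma in a bounded domain $\Omega\subset\mathbb R^3$ is modelled by a magnetic field $B$ and a pressure $P$ that solve
\begin{equation}\label{MHS}
\left\{
\begin{array}{ll}
\cu B\times B=\nabla P,\qquad \di B=0 & \text{in }\Omega,\\[1mm]
B\text{ is tangent and $P$ is constant} & \text{on }\partial\Omega.
\end{array}\right.
\end{equation}
The solutions are known as magnetohydrostatic (MHS) equilibria. They are also steady Euler flows, with Bernoulli function $-P$.

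The equilibria used for plasma confinement have nested toroidal pressure surfaces, and they are specified by two functions of one variable. For $y$ in the unit disk $D$, let $\theta$ be the polar angle and $\rho:=|y|^2/2$. We say that a $C^k$ equilibrium has \emph{profiles} $(p,\iota)$ if there is an orientation-preserving $C^{k+1}$ diffeomorphism $X:\overline D\times\mathbb R/2\pi\mathbb Z\to\overline\Omega$ such that
\begin{equation}\label{profiles}
 B\circ X=\frac{\partial_\phi X+\iota(\rho)\,\partial_\theta X}{\det DX},\qquad P\circ X=p(\rho),
\end{equation}
and the circles $X(y,\cdot)$, $y\neq0$, have linking number zero with the magnetic axis $X(0,\cdot)$. Then $2\pi\rho$ is the toroidal flux, $\iota$ is the rotational transform and $\iota'$ is the magnetic shear.

The fixed boundary problem asks for an equilibrium when $\Omega$, $p$ and $\iota$ are given. It goes back to Kruskal and Kulsrud~\cite{KK}, and stellarators are designed by solving it numerically~\cite{HW}. On a torus where $\iota$ is rational and $p'\ne0$, the integral $\oint dl/|B|$ must take the same value on all magnetic lines~\cite{Ham}. In the presence of shear these tori are dense, and Grad~\cite{Grad} argued that so many conditions cannot be met without symmetry.

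We show that the fixed boundary problem has classical solutions, with any shear, on open sets of domains. The first counterexamples to Grad's conjecture are very recent. G\'omez-Serrano, Liehr and Taylor~\cite{GLT} found smooth families with closed poloidal lines. Landreman~\cite{La} found explicit analytic families, one of which has shear; see also~\cite{ICLT,IJLCT,LS}. Peralta-Salas and Slobodeanu~\cite{PSS} obtained axisymmetric equilibria with any nonzero constant transform. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} deformed these into smooth equilibria of any knot type. Their paper is the closest to this one: it also gives $C^k$ equilibria with nonconstant transform, whose admissible variation depends on $k$. In all these nonsymmetric examples the boundary is an output of the construction. In prescribed domains, the known results include those of Lortz~\cite{Lortz}, which needs a reflection symmetry and gives $\iota=0$, and of Bruno and Laurence~\cite{BL}, where the pressure is a step function.

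By a toroidal domain of type $\Gamma$ we mean a domain isotopic to a tubular neighborhood of the knot $\Gamma$. A set of smooth domains is \emph{open} if it contains all the sufficiently $C^\infty$-small deformations of each of its members. A number $\iota_0$ is \emph{Diophantine} of exponent $\tau\geq1$ if $|l_1\iota_0+l_2|\geq c_0|l_1|^{-\tau}$ for some $c_0>0$ and all integers $l_1\neq0$ and $l_2$.

\begin{theo}\label{main}
Let $\Gamma$ be a knot, let $k\geq1$ be an integer, and let $p,\iota\in C^\infty([0,1/2])$, with $p'$ nowhere zero.
\begin{enumerate}
\item If the boundary value $\iota(1/2)$ is Diophantine, there is a nonempty open set $\mathcal U$ of smooth toroidal domains of type $\Gamma$ such that every $\Omega\in\mathcal U$ carries an MHS equilibrium $B\in C^k(\overline\Omega)$ with profiles $(p,\iota)$.
\item Without any assumption on $\iota$, some toroidal domain of type $\Gamma$ and class $C^{k+1}$ carries such an equilibrium.
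\end{enumerate}
\end{theo}

\begin{re}
Neither $\iota'$ nor $\iota'/\iota$ is assumed to be small, and $\iota$ may change sign. If $\iota'\neq0$, every domain in $\mathcal U$ carries an equilibrium that satisfies the conditions of~\cite{Ham} on a dense set of rational tori, with nonzero pressure gradient and continuous current. A generic domain in $\mathcal U$ has no Euclidean symmetry. For constant rational $\iota$, part~(2) gives Seifert fibrations, as in~\cite{PSS,EPP}, with a prescribed pressure profile.
\end{re}

The domains in $\mathcal U$ are long and thin, and $\mathcal U$ depends on $k$ and on the profiles. We do not obtain $C^\infty$ equilibria, and we do not expect ours to be smooth when there is shear. Near a rational torus $\rho=\rho_0$, the linear theory predicts a singularity $|\rho-\rho_0|^\nu$, where $\nu$ is Mercier's exponent~\cite{Mer}. Heuristically, our construction makes $\nu$ large.

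The proof uses a \emph{magnetic well} to control the resonances. We start from a straight periodic vacuum field whose transit time across one period has a nondegenerate extremum on the axis. We bend $M\gg1$ periods into the shape of $\Gamma$, much as in~\cite{GLT}, and spread the transform $\iota$ over all of them. The well makes the linearized problem coercive, uniformly in $M$, while the shear per period is only $O(1/M)$. As in Moser's theory of positive systems~\cite{Mo}, coercivity then controls a large but finite number of derivatives. A Nash--Moser iteration gives an exact equilibrium, and a second iteration moves its boundary to any nearby surface. Small divisors appear only in the second iteration, in a thin boundary layer. We compensate for them by smoothing at very different scales in the tangential and normal directions. The iterations are carried out in Section~\ref{S:NM}, the periodic field is built in Section~\ref{S:well}, and Theorem~\ref{main} is proved in Section~\ref{S:proof}.

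\section{Equilibria near approximate solutions in Hamada coordinates}\label{S:NM}

For $M\geq1$ we consider the periodic cylinders
\[
 T_r:=\{(y,z):|y|\leq r,\ z\in\mathbb R/M\mathbb Z\},\qquad T:=T_1.
\]
Vector operations refer to the flat coordinates $(y_1,y_2,z)$. We also write $y$ for the vector field $\nabla\rho$, and we regard $\cR:=\partial_\theta=(-y_2,y_1,0)$ both as a vector field and as a derivative. The $H^i$ norm is denoted by $\|\cdot\|_i$. The constants in the Sobolev and interpolation inequalities do not depend on $M$.

Following~\cite{PSS}, with $R_t$ the rotation of angle $t$, we set
\[
 \cP h:=\frac1{2\pi}\int_0^{2\pi}h(R_ty,z)\,dt,\qquad
 \cP^\perp:=I-\cP,\qquad
 \cS h:=\frac1{2\pi}\int_0^{2\pi}t\,(\cP^\perp h)(R_ty,z)\,dt.
\]
These operators are bounded on every $H^i$, and $\cR\cS=\cS\cR=\cP^\perp$, $\cP\cS=0$. A function $h$ is \emph{radial} if $\cR h=0$; it may depend on $z$. In this case $\nabla_yh=h_\rho\,y$, where $h_\rho=\int_0^1t\,(\Delta_yh)(ty,z)\,dt$. Hence $h\mapsto h_\rho$ loses at most two derivatives in $H^i$ and in $C^i$.

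Fix a smooth function $p(\rho)$ with $p'\neq0$. A \emph{configuration} $\bX=(X,J,\omega,\sigma)$ consists of an orientation-preserving immersion $X:T_r\to\mathbb R^3$ and radial functions $J>0$, $\omega$ and $\sigma$, with $\sigma$ independent of $z$. We associate with it
\[
 G:=\frac{DX^TDX}{\det DX},\qquad b:=\ez+\omega\cR,\qquad j:=\sigma b+p'J\cR,\qquad \nabla_b:=b\cdot\nabla.
\]
The fields $b$ and $j$ are divergence-free, $[\cR,b]=0$ and $\cR\times b=y$. The configuration is a \emph{solution} if its residual
\begin{equation}\label{res}
 f:=\cu(Gb)-j,\qquad g:=\det DX-J
\end{equation}
vanishes. If in addition $X$ is an embedding, then
\begin{equation}\label{BP}
 B\circ X:=J^{-1}DX\,b,\qquad P\circ X:=p(\rho)
\end{equation}
solve~\eqref{MHS}. Indeed, $B$ is divergence-free, $(\cu B)\circ X=J^{-1}DX\,j$, and the one-form dual to $\cu B\times B$ pulls back to $J^{-1}j\times b=p'y$.

When $J$ and $\omega$ do not depend on $z$, these are the coordinates of Hamada~\cite{Ham}. Allowing this dependence is what makes our estimates uniform in $M$. A similar equation for an immersion is used in~\cite{EPP}, with no boundary condition. There, too, the resonances are handled by a coercive form in which the radial displacement is kept as an unknown.

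Given $K\geq1$, we call a configuration \emph{$K$-stable} if, at every point and for all $(Q,u)\in\mathbb R^3\times\mathbb R$,
\begin{equation}\label{stable}
 |G|+|p'J|+|p'J_\rho|\leq K,\qquad
 GQ\cdot Q-2p'J\,uQ_z+p'J_\rho\,u^2\geq K^{-1}(|Q|^2+u^2).
\end{equation}
The second inequality requires the magnetic well condition $p'J_\rho>0$.

\begin{pr}\label{NM}
Given $k\geq4$ and $\tau\geq1$, there are $\delta>0$ and an integer $m\geq k$, independent of $M$, with the following property. Let $\bX_*$ be a $K$-stable configuration of class $C^{m+1}$ such that
\begin{equation}\label{small}
 \|\omega_*\|_{C^1}+\|\sigma_*\|_{C^2}\leq\delta K^{-2}.
\end{equation}
\begin{enumerate}
\item[(a)] Suppose that $\bX_*$ is defined on $T_{3/2}$. Let $H\geq K$ bound the $C^m$ norms of $DX_*$, $J_*$, $\omega_*$, $\sigma_*$, $p'$ and of the reciprocals of $\det DX_*$, $J_*$, $p'$. If the residual satisfies $\|(f,g)\|_m\leq\varepsilon\leq\delta H^{-m}$, there is a solution $\bX$ on $T$ with
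\[
 \|\bX-\bX_*\|_k\leq\varepsilon^{0.99},\qquad \int_0^M(\omega-\omega_*)\,dz=0.
\]
\item[(b)] Suppose that $\bX_*$ is a solution on $T$ and that $\omega_*=2\pi\iota(\rho)/M$, where $\iota$ is smooth and $\iota(1/2)$ is Diophantine of exponent $\tau$. Let $\Psi_*\in C^m(\mathbb R^3)$ vanish on $X_*(\partial T)$, with nonzero gradient there. Given $\varepsilon>0$, for every $\Psi$ close enough to $\Psi_*$ in $C^m$ there is a solution $\bX$ on $T$ with
\[
 \|\bX-\bX_*\|_k\leq\varepsilon,\qquad\omega=\omega_*,\qquad \Psi\circ X=0\ \text{ on }\partial T.
\]
\end{enumerate}
\end{pr}

\begin{proof}
\emph{Step~1: the linearized equations.}
Write a variation of a configuration as $W=(DX\,\xi,\dot J,\dot\omega,\dot\sigma)$. The matrix $G$ represents the Hodge star of the pulled-back metric on two-forms, and the variation $DX\,\xi$ changes it by a Lie derivative. The Lie derivative of the two-form associated with a divergence-free field $Y$ corresponds to $-\cu(\xi\times Y)$. Therefore
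\begin{equation}\label{lin}
 Df[W]=\cL_1W-\cu(\xi\times f),\qquad Dg[W]=\cL_2W+\di(g\xi),
\end{equation}
where, with $Q:=\cu(\xi\times b)+\dot\omega\cR$,
\[
 \cL_1W:=\cu(GQ-\xi\times j)-\dot\sigma b-(\sigma\dot\omega+p'\dot J)\cR,\qquad
 \cL_2W:=\di(J\xi)-\dot J.
\]

We want to solve $\cL W=-(f,g)$ for arbitrary data with $\di f=0$. Take a function $v$ and a vector field $A$ such that $w:=b\cdot A$ is radial, and set
\begin{equation}\label{ansatz}
 \xi:=\ez\times A+J^{-1}v\,b,\qquad\dot\omega:=-w_\rho,\qquad u:=\xi\cdot y=-\cR\cdot A.
\end{equation}
Then $\xi\times b=A-w\ez$ and $\cu(w\ez)=-w_\rho\cR$, so that $Q=\cu A$. Moreover,
\[
 \xi\times j=\sigma(A-w\ez)+p'Ju\,\ez-p'v\,y,\qquad
 \di(J\xi)=J_\rho u-JQ_z+\nabla_bv.
\]
We now use the identity $y\times Y=(\cR\cdot Y)b-(b\cdot Y)\cR$ with $Y=A$ and $Y=\nabla v$. This gives
\begin{equation}\label{reduced}
 \begin{aligned}
 \cL_1W+f&=\cE-(\dot\sigma+p'\cR v)\,b+p'(h+\nabla_bv-\dot J)\,\cR,\\
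 \cL_2W+g&=h+\nabla_bv-\dot J,
 \end{aligned}
\end{equation}
where
\[
 h:=J_\rho u-JQ_z+g,\qquad
 \cE:=\cu(GQ-p'Ju\,\ez)-\sigma Q+\sigma_\rho u\,b-p'h\,\cR+f.
\]

\medskip\noindent\emph{Step~2: a variational problem.}
We look for $A=a+\nabla\chi$. Let $V$ be the Hilbert space of pairs $U=(a,\chi)$ on $T_r$ such that $a\in H^1$ is normal to the boundary, $\chi$ and $\cR\chi$ belong to $L^2$, and
\begin{equation}\label{constraint}
 \cP\chi=0,\qquad\nabla_b\chi+\cP^\perp(b\cdot a)=0,\qquad\int_0^M\cP(b\cdot a)\,dz=0.
\end{equation}
For $U\in V$, the function $w=\cP(b\cdot a)$ is radial and has zero mean in $z$. Furthermore,
\begin{equation}\label{Qu}
 Q=\cu a,\qquad u=-\cR\cdot a-\cR\chi,\qquad \nabla_bu=\cR(b\cdot a)-\nabla_b(\cR\cdot a)=Q\cdot y.
\end{equation}
On $V$ we define the bilinear form
\begin{equation}\label{form}
 \cB(U,\tilde U):=\int GQ\cdot\tilde Q+\di a\,\di\tilde a-p'J(u\tilde Q_z+\tilde uQ_z)+p'J_\rho u\tilde u-\sigma Q\cdot\tilde a+\sigma_\rho u\,b\cdot\tilde a.
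\end{equation}
With the notation
\[
 \ba:=(a_1,a_2,b\cdot a),\qquad E(U):=(\ba,\nabla\ba,\cR\chi),
\]
it can be written as $\int\sC E(U)\cdot E(\tilde U)$. The matrix $\sC$ is polynomial in $(y,\omega,\nabla\omega)$ and affine in $(G,p'J,p'J_\rho,\sigma,\sigma_\rho)$.

In case~(a) we put $\Pi:=I$. In case~(b) we let $\Pi=\Pi_N$ be the projection onto the Fourier modes $e^{i(l_1\theta+2\pi l_2z/M)}$ with $|l_1|,|l_2|\leq N$. It acts on the polar components of vector fields on $T$, and componentwise on maps into $\mathbb R^3$. Since $\omega$ does not depend on $z$ in this case, $\Pi V\subset V$. Lemma~\ref{reg} below provides $U\in\Pi V$ such that
\begin{equation}\label{weak}
 \cB(U,\tilde U)=-\int(f\cdot\tilde a+p'g\tilde u)=:\int F\cdot E(\tilde U)\qquad\text{for all }\tilde U\in\Pi V.
\end{equation}

Let us recover $W$ from $U$. First solve $\Delta\varphi=\di a$ with $\varphi=0$ on the boundary, and take $\tilde U=(\nabla\varphi,-\cP^\perp\varphi)\in\Pi V$. Then $\tilde Q=0$, $\tilde u=0$, and the right-hand side of~\eqref{weak} vanishes. The last two terms of~\eqref{form} add up to $\int\sigma_\rho\varphi\,(Q\cdot y-\nabla_bu)$, which is zero by~\eqref{Qu}. Hence $\di a=0$, and for compactly supported $\tilde U$ the equation becomes
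\[
 \int\cE\cdot\tilde a-p'h\,\cR\tilde\chi=0.
\]
The test pairs with $\tilde\chi=0$ and $b\cdot\tilde a=0$ show that $\Pi\cE=\vartheta b$ for some function $\vartheta$. The pairs $(\tilde w\ez,0)$, with $\tilde w$ radial and of zero mean in $z$, show that $\cP\vartheta$ is independent of $z$. The pairs $(-\nabla_b\tilde\chi\,\ez,\tilde\chi)$ give $\nabla_b\cP^\perp\vartheta+p'\cR\Pi h=0$. We define
\[
 \dot\sigma:=\cP\vartheta,\qquad v:=\cS\vartheta/p',\qquad\dot J:=\cP\Pi h.
\]
Then $\vartheta=\dot\sigma+p'\cR v$. The function $\nabla_bv+\Pi h$ is radial, so it equals its average $\dot J$. By~\eqref{reduced},
\begin{equation}\label{solved}
 \cL W+(f,g)=(I-\Pi)\,(\cE+p'h\,\cR,\ h).
\end{equation}

In case~(a) this is an exact solution, and $\dot\omega$ has zero mean in $z$. In case~(b) we also subtract $\nabla\chi_0$ from $A$, where $\chi_0$ is the zero-mean primitive of $w$ in $z$. Since $\chi_0$ is radial, this changes neither $Q$ nor $u$, and it makes $w$ and $\dot\omega$ vanish.

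\medskip\noindent\emph{Step~3: the smoothing operators and the induction.}
We extend a differential form on $T$ to $T_{3/2}$ by the combination $\sum_{l=1}^Lc_l\Phi_l^*$ of its pullbacks. Here $\Phi_l$ replaces $|y|$ by $1-(|y|-1)/l$ and fixes $\theta$ and $z$, and $\sum_lc_l(-1/l)^i=1$ for $0\leq i<L$. For large $L$ this extension is bounded in all the norms that we use. It commutes with rotations, translations and the exterior derivative, so it preserves the condition $\di f=0$.

From now on $c$ denotes absolute constants, which may increase from line to line. They account for fixed losses of derivatives, and they do not depend on the integer $\ell$, which we choose so that $\ell\geq100(2k+c+1)$ for all of them. Set
\[
 s:=4\ell,\qquad\mu_{n+1}:=\mu_n^{3/2},\qquad\lambda_n:=\mu_n^{1/(3\tau+3)}.
\]
Only finitely many derivatives will occur. Their number depends on $k$ and $\tau$, and we take $m$ larger than it. The symbol $\lesssim$ hides factors independent of $n$ and $\mu_0$, and we require $\mu_0$ to exceed all of them. In case~(a) these factors are at most $CH^{C}$, with $C$ depending only on $k$ and $\tau$. So we can take $\mu_0:=\varepsilon^{-1/\ell}$, provided that $m$ is large and $\delta$ is small. In case~(b) any large $\mu_0$ will do.

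Let $S_n$ be the extension followed by convolution at scale $1/\mu_n$ with a radial, compactly supported mollifier whose moments of orders $1,\dots,s$ vanish. In case~(b) we first apply $\Pi_{\lambda_n}$. The operator $S_n$ preserves radial functions, functions independent of $z$, and functions of zero mean in $z$.

Let $\cF(\bX):=(f,g)$ in case~(a). In case~(b) let $\cF(\bX):=(f,g,e)$, where $e:=\Psi\circ X|_{\partial T}$. Starting from $\bX_0:=\bX_*$, we construct $\bX_{n+1}=\bX_n+S_{n+1}W_n$ on $T$ so that
\begin{equation}\label{induction}
 \|\cF(\bX_n)\|_0\leq\mu_n^{-\ell},\qquad\|W_n\|_4\leq\mu_n^{-\ell/2}.
\end{equation}
The first bound holds for $n=0$; in case~(b) this is our requirement on $\Psi$.

Assume the first bound at stage $n$ and the second at all earlier stages, and write $\mu=\mu_n$, $\lambda=\lambda_n$, $\cF=\cF(\bX_n)$. Let $\cT^\gamma$ denote iterated Lie derivatives along $\cR$ and $\partial_z$, with $\gamma=0$ in case~(a). Summing the increments, we get
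\begin{equation}\label{coef}
 \|\partial^\alpha\cT^\gamma(\bX_n-\bX_*)\|_4\lesssim\mu_0^{-\ell/2}\mu^{|\alpha|}\lambda^{|\gamma|}.
\end{equation}
In case~(a) we extend $\bX_n-\bX_*$ to $T_{3/2}$. Since $H^4\subset C^2$, the configuration $\bX_n$ is $2K$-stable. If $\delta$ is small, it satisfies the hypotheses of Lemma~\ref{reg} at all orders up to $s+c$. It also follows from~\eqref{coef} that $\|\cF\|_i\lesssim\mu^i$, and interpolation between $0$ and $s$ yields
\begin{equation}\label{interp}
 \|\cF\|_i\lesssim\mu^{2i-\ell},\qquad0\leq i\leq s.
\end{equation}

\medskip\noindent\emph{Step~4: the correction and the convergence.}
We claim that there is a variation $W$ of $\bX_n$ such that
\begin{equation}\label{claim}
 \|W\|_4\lesssim\mu^{c-\ell},\qquad\|W\|_s\lesssim\mu^{s+c},\qquad
 \|\cF+D\cF[W]\|_0+\|(I-\Pi)W\|_4\lesssim\mu^{c-2\ell},
\end{equation}
where $\Pi=\Pi_{\lambda_{n+1}}$ in case~(b).

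In case~(a) we extend $(f,g)$ to $T_{3/2}$, apply Step~2 there and restrict the result to $T$. In case~(b) we first correct the boundary residual with
\[
 W^0:=(DX\,\xi^0,0,0,0),\qquad\xi^0:=-\kappa(|y|)\,\frac{e}{y\cdot\nabla(\Psi\circ X)}\Big(\frac y{|y|},z\Big)\,y,
\]
where the cutoff $\kappa$ equals one near $1$ and vanishes near $0$. We then apply Step~2 on $T$ to the data $(f,g)+\cL W^0$, which gives a variation $W^1$, and we set $W:=W^0+W^1$. Since $\lambda_{n+1}^{2\tau+2}=\mu$, the last part of Lemma~\ref{reg} applies. In particular $\xi^1$ is tangent to $\partial T$, and so
\begin{equation}\label{bdry}
 e+De[W]=\xi^1\cdot\nabla e.
\end{equation}

In both cases the datum in~\eqref{weak} satisfies $\|F\|_0\lesssim\mu^{c-\ell}$ and $\|F\|_i\lesssim\mu^{i+c}$. By Lemma~\ref{reg}, $E:=E(U)$ satisfies the same bounds on $T$, and interpolation gives $\|E\|_i\lesssim\mu^{c+2i-\ell}$ for $i\leq s$. Recall that $\chi=\cS\cR\chi$. Thus $W$ is obtained from $E$ and the data by at most $c$ derivatives, by multiplications by functions controlled by~\eqref{coef}, and by the bounded operators $\cP$, $\cS$ and $\Pi$. The primitive in $z$ is used only in case~(b), where constants may depend on $M$. This proves the first two bounds in~\eqref{claim}.

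By~\eqref{interp}, the terms $\cu(\xi\times f)$, $\di(g\xi)$ and $\xi^1\cdot\nabla e$ in~\eqref{lin} and~\eqref{bdry} are $\lesssim\mu^{c-2\ell}$ in $L^2$. This proves the claim in case~(a).

In case~(b) it remains to bound the truncation errors. The pair $\cT^\gamma U\in\Pi V$ solves~\eqref{weak} with datum $\cT^\gamma F-[\cT^\gamma,\sC]E$. So~\eqref{coef}, the $L^2$ estimate of Lemma~\ref{reg} and induction on $|\gamma|$ give $\|\cT^\gamma E\|_0\lesssim\mu^c\lambda^{|\gamma|}$. Interpolating in each Fourier mode, we also have $\|\cT^\gamma E\|_i^2\lesssim\|\cT^{2\gamma}E\|_0\|E\|_{2i}$. Hence $\|\cT^\gamma(W,\cE,h)\|_4\lesssim\mu^c\lambda^{|\gamma|}$. Using this for all $\gamma$ of a fixed length $\ell'\geq12(\tau+1)\ell$, we obtain
\[
 \|(I-\Pi)(W,\cE,h)\|_4\lesssim\mu^c(\lambda/\lambda_{n+1})^{\ell'}\leq\mu^{c-2\ell}.
\]
In view of~\eqref{solved}, the claim follows.

We take $W_n:=W$. The smoothing error satisfies
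\[
 \|W-S_{n+1}W\|_4\lesssim\mu_{n+1}^{4-s}\|W\|_s+\|(I-\Pi)W\|_4\lesssim\mu^{c-2\ell},
\]
and Taylor's formula gives
\[
 \|\cF(\bX_{n+1})\|_0\lesssim\|\cF+D\cF[W]\|_0+\|W-S_{n+1}W\|_4+\|W\|_4^2\lesssim\mu^{c-2\ell}.
\]
By our choice of $\ell$ and $\mu_0$, this closes the induction~\eqref{induction}. Finally, $\|S_{n+1}W_n\|_k\lesssim\mu_n^{2k+c-\ell}$. So $\bX_n$ converges in $H^k$ to a zero $\bX$ of $\cF$ with $\|\bX-\bX_*\|_k\leq\mu_0^{-0.99\ell}$. The assertions about $\omega$ hold at every stage.
\end{proof}

It remains to prove the estimates for the problem~\eqref{weak}. The shear enters the interior estimate through one commutator, and this is what limits the regularity in Theorem~\ref{main}.

\begin{lm}\label{reg}
For every integer $s\geq0$ there are $\delta_s>0$ and $N_s$ with the following property. Let $r\in\{1,3/2\}$, $\mu\geq4$ and $\eta:=\delta_sK^{-2}$. Consider a $K$-stable configuration on $T_r$ such that, for $1\leq|\alpha|\leq N_s$,
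\[
 \|\omega\|_{C^1}+\|\sigma\|_{C^2}\leq\eta,\qquad|\partial^\alpha\nabla\omega|\leq\eta\mu^{|\alpha|},\qquad
 |\partial^\alpha(G,p'J,p'J_\rho,\sigma,\sigma_\rho)|\leq\mu^{|\alpha|}.
\]
Let $\Pi=I$; if $\omega$ is independent of $z$, we also allow $\Pi=\Pi_N$. Then for each $F\in H^s(T_r)$ there is a unique $U\in\Pi V$ such that $\cB(U,\tilde U)=\int F\cdot E(\tilde U)$ for all $\tilde U\in\Pi V$. With $|F|_s:=\sum_{i\leq s}\mu^{-i}\|F\|_i$, it satisfies
\begin{equation}\label{est}
 \|E(U)\|_0\leq CK\|F\|_0,\qquad\|E(U)\|_{H^s(T_{r-1/\mu})}\leq CK^{2s+1}\mu^{s+1}|F|_s,
\end{equation}
where $C$ depends only on $s$.

Suppose in addition that $r=1$, that $\omega=2\pi\iota(\rho)/M$ is as in Proposition~\ref{NM}(b), and that $\Pi=\Pi_N$ with $N^{2\tau+2}\leq\mu$. If $\mu$ is large, depending on $\iota$, then $u=0$ on $\partial T$ and
\[
 \|E(U)\|_{H^s(T)}\leq C'\mu^{s+1}|F|_s,
\]
where $C'$ depends only on $s$, $K$, $M$ and $\iota$.
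\end{lm}

\begin{proof}
Norms without a subscript are $L^2$ norms. In Steps~1--3 the implicit constants depend only on $s$.

\medskip\noindent\emph{Step~1: coercivity.}
If $a$ is normal to the boundary, integration by parts gives
\[
 \|\cu a\|^2+\|\di a\|^2=\|\nabla a\|^2+r^{-1}\|a\|_{L^2(\partial T_r)}^2.
\]
By the Poincar\'e inequality on each cross-section, the right-hand side controls $\|a\|_1^2$. Since $\cR\chi=-u-\cR\cdot a$, we find that $\|E(U)\|\lesssim\|Q\|+\|\di a\|+\|u\|$. The terms of $\cB(U,U)$ that contain $\sigma$ are $O(\eta\|E(U)\|^2)$. Thus~\eqref{stable} implies, for small $\delta_s$,
\begin{equation}\label{coercive}
 \|E(U)\|^2\lesssim K\,\cB(U,U)\qquad\text{for all }U\in V.
\end{equation}
The Lax--Milgram lemma gives existence, uniqueness and the first bound in~\eqref{est}.

\medskip\noindent\emph{Step~2: localization.}
Extend $\omega$ and $\sC$ to $\mathbb R^2\times\mathbb R/M\mathbb Z$ by reflection in $|y|$ and a cutoff. Then $|\partial^\alpha\nabla\omega|\lesssim\eta\mu^{|\alpha|}$ and $|\partial^\alpha\sC|\lesssim K\mu^{|\alpha|}$. Choose cutoffs $\kappa_0,\dots,\kappa_s$ that depend only on $|y|$ and are supported in the interior of $T_r$. We require that $\kappa_{i-1}=1$ near $\supp\kappa_i$, that $\kappa_s=1$ on $T_{r-1/\mu}$, and that $|\partial^\alpha\kappa_i|\lesssim\mu^{|\alpha|}$. Multiplication by $\kappa_i$ preserves $\Pi V$. Set
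\[
 \Lambda:=(1-\mu^{-2}\Delta)^{1/2},\qquad Z_i:=\mu\|\Lambda^{i+1}(\kappa_i\ba)\|+\|\Lambda^i(\kappa_i\cR\chi)\|.
\]
Step~1 gives $Z_0\lesssim\mu K\|F\|$. So~\eqref{est} will follow if we prove that, for $1\leq i\leq s$,
\begin{equation}\label{step}
 Z_i\lesssim K^2\cN,\qquad\text{where }\cN:=Z_{i-1}+|F|_s.
\end{equation}

Let $U':=\kappa_iU$, so that $\mu\|\Lambda^i\ba'\|+\|\Lambda^{i-1}E(U')\|\lesssim\cN$. Testing the equation for $U$ with $\kappa_i\tilde U$, we get
\begin{equation}\label{local}
 \cB(U',\tilde U)=\int F'\cdot E(\tilde U)+F''\cdot\tilde\ba.
\end{equation}
Here $F'=\kappa_iF+\sC\,(0,\nabla\kappa_i\otimes\ba,0)$, and $F''$ is the contraction with $\nabla\kappa_i$ of the middle component of $F-\sC E(U)$. Both are supported in $\supp\kappa_i$, and
\[
 \|\Lambda^iF'\|+\mu^{-1}\|\Lambda^{i-1}F''\|\lesssim K\cN.
\]

\medskip\noindent\emph{Step~3: the interior estimate.}
For $0<t<1$ let $L:=\Lambda^i(1-t^2\mu^{-2}\Delta)^{-i/2}$. This self-adjoint operator is an isomorphism of $L^2$ and of $H^1$, and it commutes with $\cR$, $\partial_z$, $\cP$ and $\Pi$. We use a standard commutator estimate: if $|\partial^\alpha\nabla\varphi|\leq\mu^{|\alpha|}$ for $|\alpha|<N_s$, then the operators
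\begin{equation}\label{comm}
 \mu\Lambda[L,\varphi]L^{-1},\qquad\mu\Lambda L^{-1}[L,\varphi]
\end{equation}
and their adjoints are bounded on $L^2$, uniformly in $t$, $\mu$ and $M$.

To see this, dilate the variables by $\mu$. The symbol of $L$ becomes $\langle\zeta\rangle^i\langle t\zeta\rangle^{-i}$, which is a temperate weight whose derivatives each gain a factor $\langle\zeta\rangle^{-1}$, uniformly in $t$. The amplitude of $[L,\mu\varphi]$ is the product of the gradient of this symbol and an average of $\nabla(\mu\varphi)$, which is now bounded together with its derivatives. So the composition and $L^2$ boundedness theorems~\cite[Sections~18.5 and~18.6]{Ho} apply. The bounds pass to periodic functions because the kernels decay rapidly away from the diagonal.

The operator $L$ does not preserve~\eqref{constraint}, but $\nabla_bL\tilde\chi=L\nabla_b\tilde\chi-[L,\omega]\cR\tilde\chi$, and the last term has zero angular mean. Hence, if $\tilde U\in\Pi V$ has compact support in the interior, the formula
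\[
 L^\sharp:(\tilde\ba,\tilde\chi)\longmapsto\kappa_{i-1}\big(L\tilde\ba+(0,0,[L,\omega]\cR\tilde\chi),\ L\tilde\chi\big)
\]
defines another such element of $\Pi V$. Let
\[
 U_1:=L^\sharp U',\qquad U_2:=L^\sharp U_1,\qquad Z:=\|E(U_1)\|<\infty.
\]
By~\eqref{comm} we have $\mu\|\Lambda[L,\omega]\cR\chi'\|\lesssim\eta\|LE(U')\|$ and $\|[L,\kappa_{i-1}]E(U')\|\lesssim\cN$. Also $\mu\|L\ba'\|\lesssim\cN$. Therefore
\begin{equation}\label{U1}
 \|E(U_1)-LE(U')\|+\mu\|\ba_1\|\lesssim\cN+\eta\|LE(U')\|\lesssim\cN+\eta Z,
\end{equation}
where the second inequality follows from the first because $\eta$ is small. Since $\|[L,\sC]E(U')\|\lesssim K\cN$, we deduce that
\begin{equation}\label{CE}
 \|L(\sC E(U')-F')-\sC E(U_1)\|\lesssim K(\cN+\eta Z).
\end{equation}

Near $\supp\kappa_i$ we have $\ba_2=L(\ba_1+\mathbf d)$ and $\chi_2=L\chi_1$, where $\mathbf d:=(0,0,L^{-1}[L,\omega]\cR\chi_1)$. By~\eqref{comm}, $\mu\|\Lambda\mathbf d\|\lesssim\eta Z$. Taking $\tilde U=U_2$ in~\eqref{local} yields
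\[
 \int L(\sC E(U')-F')\cdot\big(E(U_1)+(\mathbf d,\nabla\mathbf d,0)\big)=\int LF''\cdot(\ba_1+\mathbf d).
\]
The right-hand side is $O(K\cN(Z+\cN))$, because $\mu\|\Lambda(\ba_1+\mathbf d)\|\lesssim Z+\cN$. By~\eqref{CE}, the left-hand side equals $\cB(U_1,U_1)+O(K(\cN+\eta Z)Z)$. It follows from~\eqref{coercive} that
\[
 Z^2\lesssim K^2\eta Z^2+K^2\cN(Z+\cN).
\]
As $K^2\eta=\delta_s$ is small, $Z\lesssim K^2\cN$. Letting $t\to0$ in~\eqref{U1}, we conclude by monotone convergence that $\|\Lambda^iE(U')\|\lesssim K^2\cN$. This proves~\eqref{step}.

\medskip\noindent\emph{Step~4: the boundary layer.}
We now make the additional assumptions, and let the constants depend on $K$, $M$ and $\iota$. Write $x:=|y|$ and consider the layer $1-2/\mu\leq x\leq1$. There $N|\iota(\rho)-\iota(1/2)|\lesssim\mu^{-1/2}N^{-\tau}$. So, for large $\mu$,
\[
 |l_1\iota(\rho)+l_2|\gtrsim N^{-\tau}\qquad\text{if }0<|l_1|\leq N.
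\]
In the layer, \eqref{constraint} says that $b\cdot a$ has zero mean on each torus and that $\cR\chi$ is obtained from $b\cdot a$ by the Fourier multiplier
\[
 -\frac M{2\pi}\,\frac{l_1}{l_1\iota(\rho)+l_2}\qquad(\text{zero if }l_1=0).
\]
Its derivative of order $i$ in $x$ is $O(N^{(\tau+1)(i+1)})$. On $\partial T$ we have $b\cdot a=\cR\cdot a=0$, and hence $u=0$.

Regard the polar components of $\ba$ as a function of $x$. It takes values in the finite-dimensional space of triples of trigonometric polynomials in the range of $\Pi$ whose third entry has zero mean, with the $L^2$ norm. Every smooth function of this kind with compact support in the open layer defines an element of $\Pi V$. Apart from the entry $\partial_x\ba$, the vector $E(U)$ is obtained from $\ba(x)$ by an operator whose derivative of order $i$ in $x$ is $O(\mu^{i+1})$. The equation for $U$ is therefore a system of ordinary differential equations
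\[
 \partial_x(\mathsf A_0\partial_x\ba+\mathsf A_1\ba-F_0)=\mathsf A_1'\partial_x\ba+\mathsf A_2\ba-F_1.
\]
The operators with subscript $l$ have derivatives of order $i$ of size $O(\mu^{i+l})$, and $\|\partial_x^iF_l\|\lesssim\mu^{i+l}|F|_s$ for $i\leq s$.

The operator $\mathsf A_0$ is defined by integrating over a torus the quadratic form
\[
 G(\mathbf n\times a)\cdot(\mathbf n\times a)+(\mathbf n\cdot a)^2\geq K^{-1}|a|^2,\qquad\mathbf n:=y/|y|.
\]
So its inverse is bounded independently of $N$. Starting from Step~1 and differentiating the system, we obtain inductively that $\|\partial_x^i\ba\|\lesssim\mu^i|F|_s$ in the layer for $i\leq s+1$. Each derivative in $\theta$ or $z$ costs a factor $O(N)$, and $N\leq\mu$. This bounds $E(U)$ in $H^s$ of the layer, and~\eqref{est} covers the rest of $T$.
\end{proof}

\section{A periodic configuration with a magnetic well}\label{S:well}

In this section we consider configurations on $\{|y|\leq3/2\}\times\mathbb R$ such that
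\begin{equation}\label{periodic}
 X(y,z+1)=X(y,z)+\ez,\qquad J=J(\rho),\qquad\omega=\sigma=0.
\end{equation}
Furth and Rosenbluth~\cite{FR} observed that periodic multipole fields can produce an average magnetic well. We give an explicit example, and then add a small pressure by means of a reflection symmetry, as Lortz did~\cite{Lortz}.

\begin{lm}\label{well}
Let $p\in C^\infty([0,9/8])$ with $p'\neq0$, and let $n\geq1$. There are smooth configurations $(X^\beta,J^\beta,0,0)$ of the form~\eqref{periodic}, depending polynomially on a small parameter $\beta$, with the following properties.
\begin{enumerate}
\item $X^0$ is an embedding that maps the axis onto itself, and $\partial_{y_1}X^0(0,\cdot)$ does not wind around the axis.
\item $p'J^0_\rho>0$.
\item The residual~\eqref{res} for the pressure $\beta p$ is $O(\beta^n)$ in every $C^i$ norm.
\end{enumerate}
\end{lm}

\begin{proof}
\emph{Step~1: the vacuum field.}
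Let $d$ be an even trigonometric polynomial with $d(z+1/2)=-d(z)$, and set
\[
 \alpha_{1,2}:=\pm d-\tfrac13\log\cosh2d,\qquad B_0:=e^{-\alpha_1-\alpha_2},\qquad h_0:=\int_0^zB_0,\qquad h_2:=\tfrac12B_0d'.
\]
The functions $h_0'$ and $h_2$ are periodic and analytic. Hence the series
\[
 \Phi:=\sum_{l\in\{0,2\}}\operatorname{Re}(x_1+ix_2)^l\sum_{\nu\geq0}\frac{(-1)^\nu\,l!}{4^\nu\,\nu!\,(\nu+l)!}\,|x|^{2\nu}h_l^{(2\nu)}(z)
 =h_0+\tfrac12B_0(\alpha_1'x_1^2+\alpha_2'x_2^2)+O(|x|^4)
\]
converges for small $x=(x_1,x_2)$. Its sum is harmonic and odd in $z$, and $\nabla\Phi$ is periodic.

Near the axis, the lines of $\nabla\Phi$ are graphs $x_i(z)=e^{\alpha_i(z)}s_i+O(|s|^2)$, where $s_i:=e^{-\alpha_i(0)}x_i(0)$. They are even in $z$, so $x(1/2)=x(-1/2)$ and they are all periodic. The time needed to cross one period is
\[
 q(s)=\int_0^1\frac{dz}{\partial_z\Phi}=q(0)+I_1s_1^2+I_2s_2^2+O(|s|^3),\qquad
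 I_i:=-\frac12\int_0^1\frac{(B_0\alpha_i')'e^{2\alpha_i}}{B_0^2}\,dz.
\]
Integrating by parts and writing $t:=\tanh2d$, we find
\[
 I_1=\int_0^1e^{3\alpha_1+\alpha_2}\alpha_1'(2\alpha_1'+\alpha_2')\,dz
 =\int_0^1\frac{(1+t)(1-\frac23t)(1-2t)}{(\cosh2d)^{1/3}}\,(d')^2\,dz.
\]
The same formula holds for $I_2$ with $-t$ in place of $t$. The shift $z\mapsto z+1/2$ changes the sign of $t$, so
\[
 I_1=I_2=\int_0^1\frac{1-\frac43\tanh^22d}{(\cosh2d)^{1/3}}\,(d')^2\,dz.
\]
This is positive if $d$ is small and nonzero. On the other hand, the weight is negative where $|d|\geq1$. So the integral is negative for a smooth $d$, with the required symmetries, that oscillates fast enough in that region. It remains negative for a long partial sum of the Fourier series of $d$. We can thus choose $d$ so that $I_1$ has the sign of $p'$.

By the isochore Morse lemma~\cite{CV}, near a nondegenerate extremum of a function on a surface with an area form there are smooth coordinates $y$ in which the form is $dy_1\wedge dy_2$ and the function depends smoothly on $|y|^2$. We apply this to $q$ and to the flux form of $\nabla\Phi$ on $\{z=0\}$, and write $q=J^0(\rho)$. After multiplying $\Phi$ by a large constant, we may assume that the chart covers $\{|y|\leq3/2\}$ and that $p'J^0_\rho>0$ there.

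Let $X^0(y,z)$ be the image of the point with coordinates $y$ under the flow of $\nabla\Phi$ at time $J^0(\rho)z$. Then~\eqref{periodic} holds, $\partial_zX^0=J^0\,\nabla\Phi\circ X^0$ and $\det DX^0=J^0$. So the residual vanishes for $\beta=0$. Property~(1) follows from the formula for $x_i(z)$.

\medskip\noindent\emph{Step~2: the expansion in $\beta$.}
Call a vector field \emph{even} if its horizontal part is even in $z$ and its vertical part is odd, and \emph{odd} in the opposite case. The curl exchanges the two classes. The map $X^0$ is even, and the matrix $G$ of an even map preserves both classes. Hence the residual of an even map consists of an even divergence-free field and an even function.

We determine the coefficients of $X^\beta$ and $J^\beta$ successively. At each order we need an even periodic field $\xi=\xi_h+\xi_z\ez$ and a function $\dot J(\rho)$ such that
\[
 \cu(G^0Q)=-f,\qquad\di(J^0\xi)-\dot J=-g,\qquad\text{where }Q=\partial_z\xi_h-(\di\xi_h)\,\ez.
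\]
Here $f$ and $g$ are smooth, periodic and even, and $\di f=0$.

Write $f=\cu Y$ with $Y$ odd and periodic. Set $Q:=(G^0)^{-1}(\nabla\varphi-Y)$, where $\varphi$ is the periodic solution of the elliptic equation $\di Q=0$ that vanishes on the boundary. By uniqueness $Q$ is odd, so its horizontal part $Q_h$ has zero mean in $z$. Choose $\xi_h(\cdot,0)$ with divergence $-Q_z(\cdot,0)$ and integrate $\partial_z\xi_h=Q_h$. The resulting field is even and periodic, and it solves the first equation.

Now let $h:=\di(J^0\xi_h)+g$, and let $\bar h$ be its mean in $z$. Adding $\ez\times\nabla\chi(y)$ to $\xi_h$ leaves $Q$ unchanged and changes $h$ by $-J^0_\rho\cR\chi$. The choice $\chi=\cS\bar h/J^0_\rho$ makes $\bar h$ radial. Then $\dot J:=\bar h$ and $\xi_z:=(J^0)^{-1}\int_0^z(\bar h-h)\,dz$ solve the second equation.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S:proof}

Extend $p$ and $\iota$ smoothly to $[0,9/8]$, keeping $p'\neq0$. Let $\tau$ be a Diophantine exponent of $\iota(1/2)$ in part~(1), and let $\tau=1$ in part~(2). Let $(\delta_2,m_2)$ be the constants of Proposition~\ref{NM} for the index $k+3$, and let $(\delta_1,m_1)$ be those for the index $m_2+3$. We apply Lemma~\ref{well} with $n:=100m_1$ and set
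\[
 \beta:=M^{-1/n},
\]
where $M$ is a large integer. The constants $C$ below do not depend on $M$.

We first bend the periodic configuration. Rescale $\Gamma$ to have length one and parametrize it by arc length. Choose a smooth periodic positive orthonormal frame $(\mathbf e_1,\mathbf e_2,\Gamma')$ such that the push-off of $\Gamma$ along $\mathbf e_1$ has linking number zero with $\Gamma$. Define
\[
 \Xi(x_1,x_2,z):=M\,\Gamma(z/M)+x_1\mathbf e_1(z/M)+x_2\mathbf e_2(z/M).
\]
On a cylinder of fixed radius and period $M$, this is an embedding with bi-Lipschitz constants independent of large $M$. Moreover $D\Xi^TD\Xi=I+O(1/M)$ in every $C^i$ norm. On $T_{3/2}$ we consider the pressure $\beta p$ and the configuration
\[
 \bX_*:=\big(\Xi\circ X^\beta,\ J^\beta,\ \omega_*,\ 0\big),\qquad\omega_*:=2\pi\iota(\rho)/M.
\]
Its residual is $O(\beta^n+1/M)=O(1/M)$ in every $C^i$ norm, and hence at most $\varepsilon:=CM^{-1/2}$ in $H^{m_1}$.

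By Lemma~\ref{well}(2), the quadratic form in~\eqref{stable} is bounded from below by
\[
 C^{-1}|Q|^2-C\beta|u||Q|+C^{-1}\beta u^2.
\]
So, for large $M$, the configuration $\bX_*$ is $K$-stable with $K=C/\beta$, and we can also take $H=C/\beta$. Both~\eqref{small} and the inequality $\varepsilon\leq\delta_1H^{-m_1}$ hold for large $M$. Proposition~\ref{NM}(a) gives a solution $\bX=(X,J,\omega,\sigma)$ on $T$ with
\begin{equation}\label{close}
 \|\bX-\bX_*\|_{m_2+3}\leq M^{-0.49},\qquad\int_0^M(\omega-\omega_*)\,dz=0.
\end{equation}
It is of class $C^{m_2+1}$ and it is $2K$-stable. The derivative of $X-\Xi\circ X^0$ is uniformly small, so the segment joining these two maps consists of embeddings. Hence $X(T)$ is of type $\Gamma$. By Lemma~\ref{well}(1) and the choice of the frame, the circles $X(y,\cdot)$ have linking number zero with the axis.

Next we straighten the magnetic lines. By~\eqref{close}, the formulas
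\[
 \zeta:=\int_0^z(\omega-\omega_*)\,dz,\qquad\Theta(y,z):=(R_{\zeta(y,z)}y,z)
\]
define a volume-preserving diffeomorphism of $T$, which is isotopic to the identity. It preserves $\rho$, $z$ and $\cR$, and it maps $\ez+\omega_*\cR$ to $\ez+\omega\cR$. Therefore
\[
 \hat\bX:=(X\circ\Theta,\ J,\ \omega_*,\ \sigma)
\]
is also a solution. In terms of the angle $\phi=2\pi z/M$, the corresponding equilibrium~\eqref{BP} has the form~\eqref{profiles}, with profiles $(\beta p,\iota)$. Multiplying the embedding by $\beta^{1/4}$ multiplies $B$ by $\beta^{-1/2}$ and $P$ by $\beta^{-1}$, which gives the profiles $(p,\iota)$. This proves part~(2).

To prove part~(1), we check that Proposition~\ref{NM}(b) applies to $\hat\bX$. The Cauchy--Schwarz inequality in $z$ and the Sobolev inequality in $y$ give
\[
 |\nabla\zeta|\leq CM^{1/2}\|\omega-\omega_*\|_3\leq CM^{0.01}.
\]
So $D\Theta$ and its inverse are $O(M^{0.01})$. The matrix of $\hat\bX$ is $D\Theta^T(G\circ\Theta)D\Theta$, and $D\Theta$ preserves vertical components. Since $\beta\geq M^{-0.01}$, it follows that $\hat\bX$ is $\hat K$-stable with $\hat K:=CM^{0.03}$. For large $M$ we then have
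\[
 \|\omega_*\|_{C^1}+\|\sigma\|_{C^2}\leq CM^{-0.49}\leq\delta_2\hat K^{-2},
\]
as required. We now fix $M$.

Choose $\Psi_*\in C^{m_2}(\mathbb R^3)$, equal to one outside a compact set, such that zero is a regular value and $X(T)=\{\Psi_*\leq0\}$. Consider the domains $\{\Psi<0\}$, where $\Psi$ is smooth, equals one outside a compact set and lies in a small open $C^{m_2}$ ball around $\Psi_*$. They form a nonempty open set of smooth toroidal domains of type $\Gamma$. For each such $\Psi$, Proposition~\ref{NM}(b) provides a solution with $\omega=\omega_*$ whose first component is $C^{k+1}$-close to $X\circ\Theta$. This component is therefore an embedding with the same linking numbers. It maps $\partial T$ into the connected surface $\{\Psi=0\}$, hence onto it, so its image is $\{\Psi\leq0\}$. Rescaling all these domains by $\beta^{1/4}$ gives the set $\mathcal U$, and the theorem is proved.

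\begin{re}
The equilibria of Theorem~\ref{main} satisfy the energy principle of~\cite{BFKK} for displacements $\xi$ tangent to the boundary. Omitting the nonnegative compression term, the potential energy is
\[
 \delta W=\int_\Omega|\cu(\xi\times B)|^2-\xi\cdot\big(\cu B\times\cu(\xi\times B)\big)+(\xi\cdot\nabla P)\di\xi.
\]
Pull $\xi$ back to $T$ and write $\xi\times b=a+\nabla\varphi$, with $\di a=0$ and $\varphi=0$ on $\partial T$. Then $U=(a,\cP^\perp\varphi)$ belongs to $V$. Integration by parts, the Lie derivative of the identity $j\times b=J\nabla p$, and the formulas~\eqref{reduced} and~\eqref{Qu} give
\[
 \delta W=\int_T\cu(GQ-\xi\times j)\cdot(\xi\times b)+p'u\di(J\xi)=\cB(U,U).
\]
By~\eqref{coercive}, $\delta W$ controls the squared $L^2$ norms of $\cu(\xi\times B)$ and $\xi\cdot\nabla P$.
\end{re}

\end{document}
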